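\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\nin}{\noindent}
\begin{document}

\begin{center}
{\bf THE BANACH SPACES IN WHICH MOMENT CONDITIONS\\ CHARACTERIZE LIL BEHAVIOR}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\nin
By a theorem of Ledoux and Talagrand, in a Banach space of type 2 the moment conditions that are necessary for the law of the iterated logarithm are also sufficient. We show that this property does not characterize type 2, and we determine the spaces that have it. They are described by a type 2 inequality with a weak variance correction, and the same inequality governs all regular normalizations $\sqrt{nh(n)}$. A second inequality describes the spaces in which the moment conditions suffice for every normalizing sequence. Both classes are strictly larger than the class of type 2 spaces. Their type 2 constants on $k$ vectors are $O(\sqrt{\log^*k})$, and the exponent $1/2$ cannot be lowered. The main tool is a decomposition lemma by which both inequalities improve themselves.
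\end{abstract}

\nin{\it Short title:} LIL behavior and type 2

\section{Introduction}

Throughout, $B$ is a real separable Banach space and $B_1^*$ is the unit ball of its dual. Given a $B$-valued random variable $X$, we denote by $S_n$ the sum of $n$ independent copies $X_1,\ldots,X_n$ of $X$. We write $Lt=\log\max(t,e)$, $LLt=L(Lt)$ and $L_3t=L(LLt)$.

Our starting point is the law of the iterated logarithm (LIL) of Ledoux and Talagrand (1988).\medskip

\nin{\bf Theorem A} {\it The sequence $\{S_n/\sqrt{2nLLn}\}$ is almost surely bounded (the bounded LIL) if and only if
\begin{equation}\label{LT1}
\E X=0,\qquad \E\|X\|^2/LL\|X\|<\infty,\qquad \E f^2(X)<\infty\ \ (f\in B^*),
\end{equation}
and
\begin{equation}\label{LT2}
\{S_n/\sqrt{2nLLn}\}\mbox{ is bounded in probability.}
\end{equation}
It is almost surely relatively compact (the compact LIL) if and only if (\ref{LT1}) holds, $\{f^2(X):f\in B_1^*\}$ is uniformly integrable and $S_n/\sqrt{2nLLn}\to0$ in probability.}\medskip

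Condition (\ref{LT1}) can be read off the law of $X$, whereas (\ref{LT2}) is itself a limit theorem for $S_n$. One would therefore like to know when (\ref{LT2}) can be omitted. This is so in Hilbert space (Goodman, Kuelbs and Zinn (1981)) and in every space of type 2 (Ledoux and Talagrand (1991), Corollary 8.8).

For other classical limit theorems the corresponding question has an exact answer. A finite second moment suffices for the central limit theorem precisely in type 2 spaces (Hoffmann-J{\o}rgensen and Pisier (1976)). For $1<p<2$, a finite $p$-th moment suffices for the Marcinkiewicz--Zygmund law precisely in type $p$ spaces (de Acosta (1981)). For the LIL there is a partial converse. Pisier (1976) proved that if all centered square integrable variables satisfy the bounded LIL, then $B$ has type $p$ for every $p<2$; see also Ledoux (1981) and Cuny (2015). This leaves the following problem.\medskip

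\nin\emph{In which Banach spaces does (\ref{LT1}) imply the LIL? Are they the spaces of type 2?}\medskip

\nin We remember the second question from Ledoux and Talagrand (1991), though we cannot give a page reference, and we know of no answer in the literature.

The problem also arises for other normalizations. Call $\{c_n\}$ a \emph{normalizing sequence} if $0<c_n/\sqrt n\nearrow\infty$ and if, for each $\epsilon>0$, we have $c_n/c_m\le(1+\epsilon)n/m$ whenever $n>m$ and $m$ is large enough. Put
\[
H(t)=\sup_{f\in B_1^*}\E f^2(X)I\{\|X\|\le t\},\qquad \beta_0=\limsup_{n\to\infty}\E\|S_n\|/c_n,
\]
\begin{equation}\label{alpha}
\alpha_0=\inf\Big\{\alpha>0:\ \sum_{n=1}^\infty\frac1n\exp\Big(-\frac{\alpha^2c_n^2}{2nH(c_n)}\Big)<\infty\Big\}\in[0,\infty].
\end{equation}
Einmahl and Li (2008, Theorem 5 and Lemma 1) proved the following extension of their results on the line (Einmahl and Li (2005)).\medskip

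\nin{\bf Theorem B} {\it Let $\{c_n\}$ be a normalizing sequence and suppose that
\begin{equation}\label{MOM}
\E X=0,\qquad \sum_{n=1}^\infty\PP\{\|X\|\ge c_n\}<\infty.
\end{equation}
Then $\alpha_0\vee\beta_0\le\limsup_{n}\|S_n\|/c_n\le\alpha_0+\beta_0$ almost surely. Moreover, $\beta_0=0$ if and only if $S_n/c_n\to0$ in probability.}\medskip

Thus, for a centered variable, (\ref{MOM}) and $\alpha_0<\infty$ are necessary for $\{S_n/c_n\}$ to be almost surely bounded. We call $B$ an \emph{LIL space for} $\{c_n\}$ if they are also sufficient. When $c_n=\sqrt{2nLLn}$ we have $\alpha_0^2=\sup_{f\in B_1^*}\E f^2(X)$, and the two conditions amount to (\ref{LT1}). Einmahl and Li observe that in type 2 spaces $\beta_0=0$, so that these are LIL spaces for all normalizing sequences.

In this paper we answer both of the above questions. There are spaces without type 2 that are LIL spaces for every normalizing sequence. We characterize these spaces, as well as the LIL spaces for the classical sequence, and we show how close to type 2 they have to be.

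\section{Statement of main results}

Let $\{\ve_i\}$ be independent random signs, independent of all other variables. For a finite family $x=(x_1,\ldots,x_N)$ in $B$ set
\[
R(x)=\E\Big\|\sum_i\ve_ix_i\Big\|,\quad s(x)=\Big(\sum_i\|x_i\|^2\Big)^{1/2},\quad w(x)=\sup_{f\in B_1^*}\Big(\sum_if^2(x_i)\Big)^{1/2}.
\]
Let $T_k$ be the least constant such that $R(x)\le T_k\,s(x)$ for all families with $k$ members. The space has type 2 if and only if $\sup_kT_k<\infty$. By $\log^*k$ we mean the least $m\ge1$ such that the $m$-th iterate of $L$ equals 1 at $k$. We begin with the negative answer to the second question.

\begin{theo}\label{T1}
Let $0<\theta<1/2$. There is a uniformly convex Banach space $B$ with an unconditional basis which is an LIL space for every normalizing sequence, and for which $T_k\ge c(\log^*k)^\theta$, $k\ge1$, with some $c>0$. In particular, (\ref{LT1}) is equivalent to the bounded LIL in $B$, but $B$ is not of type 2.
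\end{theo}

We turn to the first question. Say that $B$ has \emph{property} (HW), for Hartman--Wintner, if there is a constant $C$ such that for all families $x=(x_1,\ldots,x_N)$ and all $k\ge1$,
\begin{equation}\label{HW0}
\frac1{N^k}\sum_{i_1,\ldots,i_k=1}^NR(x_{i_1},\ldots,x_{i_k})\le C\sqrt{k/N}\,\big(s(x)+\sqrt{LLk}\;w(x)\big).
\end{equation}
This is an isomorphic invariant that depends only on the finite-dimensional subspaces of $B$. For a random variable $Y$ with independent copies $Y_i$, write
\[
M_k(Y)=\E\Big\|\sum_{i=1}^k\ve_iY_i\Big\|,\qquad \|Y\|_2^2=\E\|Y\|^2,\qquad \sigma^2(Y)=\sup_{f\in B_1^*}\E f^2(Y).
\]
Then (\ref{HW0}) is the inequality
\begin{equation}\label{HW}
M_k(Y)\le C\sqrt k\,\big(\|Y\|_2+\sqrt{LLk}\;\sigma(Y)\big)
\end{equation}
for $Y$ uniformly distributed on a finite family. Both sides are continuous in $L_2$, so (HW) is equivalent to (\ref{HW}) for all square integrable $Y$.

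Let $\mathcal H$ be the class of continuous, non-decreasing, slowly varying functions $h:[0,\infty)\to(0,\infty)$. For unbounded $h\in\mathcal H$ put $\Psi(t)=\sqrt{th(t)}$ and $a_n=\Psi(n)$. Then $\{a_n\}$ is a normalizing sequence, and the series in (\ref{MOM}) converges if and only if $\E\Psi^{-1}(\|X\|)<\infty$. We call $h\in\mathcal H$ \emph{regular} if $h(t)/LLt$ is eventually non-decreasing and, for some $0<\tau<1$,
\begin{equation}\label{reg}
h\big(t\exp((Lt)^\tau)\big)/h(t)\to1,\qquad t\to\infty.
\end{equation}
Condition (\ref{reg}) says that $h$ lies in one of the classes $\mathcal H_q$, $q<1$, of Einmahl and Li. Examples of regular functions are $2LLt$, $(LLt)^p$ with $p\ge1$, $(Lt)^r$ with $r>0$, and $\exp((Lt)^q)$ with $0<q<1$.

\begin{theo}\label{T2}
Let $h$ be regular. Then $B$ is an LIL space for $\{a_n\}$ if and only if it has property {\rm(HW)}. More precisely, with $c_n=a_n$:
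\begin{itemize}
\item[\rm(i)] If $B$ has {\rm(HW)}, then (\ref{MOM}) and $\alpha_0<\infty$ imply $\beta_0=0$. Hence $\limsup_n\|S_n\|/a_n=\alpha_0$ a.s.\ for every $X$ satisfying (\ref{MOM}).
\item[\rm(ii)] If $B$ does not have {\rm(HW)}, then for all $\epsilon>0$ and $0<\beta\le\infty$ there is a symmetric $X$ satisfying (\ref{MOM}) with $\alpha_0\le\epsilon$ and $\beta_0=\beta$.
\end{itemize}
\end{theo}

So the class of LIL spaces is the same for all regular $h$. In the classical case, the questions about the bounded LIL, the compact LIL and the value of the limsup all have the same answer.

\begin{cor}\label{C1}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] $B$ has property {\rm(HW)}.
\item[\rm(b)] Every $X$ satisfying (\ref{LT1}) satisfies the bounded LIL.
\item[\rm(c)] Every $X$ satisfying (\ref{LT1}) for which $\{f^2(X):f\in B_1^*\}$ is uniformly integrable satisfies the compact LIL.
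\item[\rm(d)] Whenever the bounded LIL holds, $\limsup_n\|S_n\|/\sqrt{2nLLn}=\sigma(X)$ a.s.
\end{itemize}
\end{cor}

To cover all normalizing sequences we need a stronger condition. Put
\[
W(x)=\max_{1\le k\le N}\sqrt{LLk}\;w(x_k,\ldots,x_N),
\]
and say that $B$ has \emph{property} (U), for universal, if there is a constant $C$ such that for all finite families
\begin{equation}\label{U}
R(x)\le C\big(s(x)+W(x)\big).
\end{equation}

\begin{theo}\label{T3}
$B$ is an LIL space for every normalizing sequence if and only if it has property {\rm(U)}. More precisely:
\begin{itemize}
\item[\rm(i)] If $B$ has {\rm(U)}, then $\limsup_n\|S_n\|/c_n=\alpha_0$ a.s.\ for every normalizing sequence and every $X$ satisfying (\ref{MOM}).
\item[\rm(ii)] If $B$ does not have {\rm(U)}, there are an unbounded $h\in\mathcal H$ and a symmetric $X$ such that, with $c_n=a_n$, (\ref{MOM}) holds, $\alpha_0=0$ and $\limsup_n\|S_n\|/a_n=\infty$ a.s.
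\end{itemize}
\end{theo}

By Theorems \ref{T2} and \ref{T3} we have
\[
\mbox{type 2}\ \Longrightarrow\ \mbox{(U)}\ \Longrightarrow\ \mbox{(HW)}.
\]
Theorem \ref{T1} shows that the first arrow cannot be reversed. Neither can the second: we prove in Sect.\ 5.3 that the dual of the 2-convexified Tsirelson space has (HW) but not (U). All these spaces are nevertheless extremely close to type 2.

\begin{theo}\label{T4}
If (\ref{LT1}) implies the bounded LIL in $B$, then $T_k=O(\sqrt{\log^*k})$.
\end{theo}

By Theorem \ref{T1} the exponent $1/2$ cannot be lowered. We do not know whether the order $\sqrt{\log^*k}$ itself is attained. Type 2 is recovered if one asks for the LIL in a space of $B$-valued sequences.

\begin{cor}\label{C2}
Let $2\le p<\infty$. Then $B$ has type 2 if and only if (\ref{LT1}) implies the bounded LIL in $\ell_p(B)$.
\end{cor}

Here is the plan of the paper. A direct application of (\ref{HW}) only bounds $\beta_0$ by a multiple of $\alpha_0$. To get $\beta_0=0$, we show in Sect.\ 3 that (\ref{HW}) and (\ref{U}) imply stronger versions of themselves. This rests on a decomposition lemma, proved by a greedy refinement in the spirit of the weak regularity lemma of Frieze and Kannan (1999). Iterating the lemma gives the bound on $T_k$; an iteration of a similar kind was used by Johnson and Naor (2010) to study the Johnson--Lindenstrauss lemma. Sect.\ 4 contains the proofs of Theorems \ref{T2}--\ref{T4} and of the corollaries. The examples are in Sect.\ 5. The first one is elementary and can be read on its own. It builds on sums of spaces $\ell_{p_j}^{d_j}$ with $p_j\to2$, which are a familiar source of nearly Hilbertian spaces (see Johnson (1980)).

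\section{A decomposition lemma and improved inequalities}

From now on $C$ denotes a constant that may change from line to line. It may depend on $B$ and on the given function $h$, but not on the vectors or random variables under consideration. Let $\{g_i\}$ be independent standard normal variables and put $\Gamma(x)=\E\|\sum_ig_ix_i\|$.

We use without comment the following standard facts, found in Chapters 3, 4 and 9 of Ledoux and Talagrand (1991). All moments of the norm of a Rademacher or Gaussian sum are equivalent. We have $R(x)\le\sqrt{\pi/2}\,\Gamma(x)$. Deleting members of $x$ does not increase $R(x)$, and $\Gamma(x)$ increases with the quadratic form $f\mapsto\sum_if^2(x_i)$. Finally, $M_k(Y)$ is a seminorm in $Y$, is non-decreasing in $k$ and is at most $k\E\|Y\|$. We also need a result of Maurey and Pisier (1976).\medskip

\nin{\bf Fact A} {\it If $B$ has type $p$ for some $p>1$, there is $\nu<\infty$ such that, for all finite families, $(\sum_i\|x_i\|^\nu)^{1/\nu}\le CR(x)$ and $\Gamma(x)\le CR(x)$.}\medskip

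Next we record two sampling inequalities. Let $N\le n$, and let $Z$ be equal to $x_i$ with probability $1/n$ for each $i\le N$, and to $0$ otherwise. Then
\begin{equation}\label{samp1}
M_n(Z)\ge R(x)/2.
\end{equation}
If $k$ divides $n$ and $\zeta$ is a Bernoulli variable with mean $k/n$, independent of $Y$, then
\begin{equation}\label{samp2}
M_n(\zeta Y)\ge M_k(Y)/2.
\end{equation}
For (\ref{samp1}), keep only the first occurrence of each index $i$ in the sample. For (\ref{samp2}), cut the sample into $k$ equal blocks and keep in each block only the first term with $\zeta=1$. Each index, respectively each block, is represented with the same probability, which is at least $1-1/e$. Jensen's inequality now gives both bounds.

Each of (HW) and (U) implies that, for families with $N$ members,
\begin{equation}\label{P}
R(x)\le C\big(s(x)+\sqrt{LLN}\;w(x)\big).
\end{equation}
For (U) this is clear. For (HW), take $k=N$ in (\ref{HW0}) and use (\ref{samp1}). \emph{We assume (\ref{P}) for the rest of this section.}

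Since $w\le s$, we have $T_k\le C\sqrt{LLk}$. It follows that $B$ has type $3/2$. Indeed, if $\sum_i\|x_i\|^{3/2}=1$ and the norms are non-increasing, then $\|x_i\|\le i^{-2/3}$, and splitting into dyadic blocks gives $R(x)\le\sum_{j\ge0}T_{2^j}2^{-j/6}\le C$. So Fact A applies, and $R$ and $\Gamma$ are equivalent.

\begin{lem}\label{Lw}
For independent random variables $Y_1,\ldots,Y_n$ with finite third moments,
\[
\E w^2(Y_1,\ldots,Y_n)\le\sup_{f\in B_1^*}\sum_i\E f^2(Y_i)+C\Big(\sum_i\E\|Y_i\|^3\Big)^{2/3}.
\]
\end{lem}
{\bf Proof.} We follow the argument for Lemma 6.6 in Ledoux and Talagrand (1991). By symmetrization, the left side exceeds the first term on the right by at most $2\E\sup_f|\sum_i\ve_if^2(Y_i)|$. Apply the contraction principle (Theorem 4.12 in the same book) to the numbers $t_i=\|Y_i\|f(Y_i)$ and the contractions $t\mapsto\min(t^2,\|Y_i\|^4)/(2\|Y_i\|^2)$. This bounds the excess by $8\E\|\sum_i\ve_i\|Y_i\|Y_i\|$. Now use type $3/2$ and Jensen's inequality. $\Box$\medskip

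The next lemma is our main tool. It says that the weak variance of any random variable is almost entirely carried by a bounded number of directions.

\begin{lem}\label{Ldec}
There is a constant $\kappa$ with the following property. For every square integrable $Y$ and $0<\delta\le1/2$, there are a measurable partition $A_1,\ldots,A_N$ of the probability space, with $N\le\exp(\delta^{-\kappa})$, and vectors $u_1,\ldots,u_N$ in the unit ball of $B$, such that
\[
Y'=\|Y\|\sum_{a=1}^Nu_aI_{A_a}\qquad\mbox{and}\qquad Y''=Y-Y'
\]
satisfy $\sigma(Y'')\le\delta\|Y\|_2$ and $\E f^2(Y)=\E f^2(Y')+\E f^2(Y'')$ for all $f\in B^*$.
\end{lem}
{\bf Proof.} We may assume $\|Y\|_2=1$. Let $d\QQ=\|Y\|^2d\PP$ and $V=Y/\|Y\|$. In this proof all expectations are taken under $\QQ$. It is enough to find a $\sigma$-field $\mathcal F$, generated by at most $\exp(\delta^{-\kappa})$ disjoint sets, such that
\begin{equation}\label{stop}
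\E f^2\big(V-\E[V|\mathcal F]\big)\le\delta^2,\qquad f\in B_1^*.
\end{equation}
We can then take for $A_a$ these sets and for $u_a$ the values of $\E[V|\mathcal F]$ on them.

Start with the trivial $\sigma$-field $\mathcal F_0$. If $\mathcal F_{j-1}$ does not satisfy (\ref{stop}), choose $f_j\in B_1^*$ such that $\xi_j=f_j(V-\E[V|\mathcal F_{j-1}])$ has $\E\xi_j^2>\delta^2$. Let $\chi_j\in\{-1,1\}$ be the sign of $\xi_j$, let $\mathcal F_j$ be generated by $\mathcal F_{j-1}$ and $\chi_j$, and set $\phi_j=\chi_j-\E[\chi_j|\mathcal F_{j-1}]$. The $\phi_j$ are orthogonal and $\E\phi_j^2\le1$. Since $|\xi_j|\le2$,
\[
f_j(\E\phi_jV)=\E\chi_j\xi_j=\E|\xi_j|>\delta^2/2.
\]
Thus the vectors $v_j=\E(\phi_jV)/(\E\phi_j^2)^{1/2}$ have norm greater than $\delta^2/2$.

Suppose that $m$ steps have been carried out. For each of the at most $2^m$ atoms $A$ of $\mathcal F_m$, let $x_A=\QQ(A)^{1/2}\E[V|A]$. Then $s(x)\le1$. The $\phi_j$ are $\mathcal F_m$-measurable, so Bessel's inequality gives $\sum_{j\le m}f^2(v_j)\le\sum_Af^2(x_A)$ for all $f$. By Fact A,
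\[
m^{1/\nu}\delta^2/2\le C\,\Gamma(v_1,\ldots,v_m)\le C\,\Gamma(x)\le CT_{2^m}\le C\sqrt{Lm}.
\]
Hence $m\le C\delta^{-4\nu}$. The construction therefore stops, and $2^m\le\exp(\delta^{-\kappa})$ for a suitable $\kappa$. $\Box$\medskip

Given a family $x=(x_1,\ldots,x_n)$, apply the lemma to $Y(i)=\sqrt n\,x_i$ on $\{1,\ldots,n\}$ with the uniform measure. Put $y_a=(\sum_{i\in A_a}\|x_i\|^2)^{1/2}u_a$ and $z_i=Y''(i)/\sqrt n$. We obtain a family $y$ with at most $\exp(\delta^{-\kappa})$ members and a family $z$ with $n$ members such that
\begin{equation}\label{split}
\begin{gathered}
\sum_if^2(x_i)=\sum_af^2(y_a)+\sum_if^2(z_i),\qquad f\in B^*,\\
s(y)\le s(x),\quad w(y)\le w(x),\quad s(z)\le2s(x),\quad w(z)\le\delta s(x).
\end{gathered}
\end{equation}
By the first line, the Gaussian sum of $x$ has the law of the sum of independent Gaussian sums of $y$ and $z$.

We now derive the two improved inequalities.

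\begin{prop}\label{P1}
If $B$ has {\rm(HW)}, then for all $k\ge1$ and all square integrable $Y$,
\[
M_k(Y)\le C\sqrt k\,\big(\|Y\|_2+\sqrt{L_3k}\;\sigma(Y)\big).
\]
\end{prop}
{\bf Proof.} Let $\|Y\|_2=1$ and write $\sigma=\sigma(Y)$. Apply Lemma \ref{Ldec} with $\delta=(4LLk)^{-1/2}$. The number $N$ of sets satisfies $LL(3N^2)\le CL_3k$. If $k\le N^2$ the claim thus follows from (\ref{HW}), so let $k>N^2$. As $\|Y''\|\le2\|Y\|$, inequality (\ref{HW}) gives $M_k(Y'')\le C\sqrt k$. With $t=\sqrt k/N$, write $Y'=V+Z$, where
\[
V=Y'I\{\|Y\|\le t\},\qquad Z=Y'I\{\|Y\|>t\}.
\]
Both variables have $\|\cdot\|_2\le1$ and $\sigma(\cdot)\le\sigma$.

Consider $V$ first. Let $\xi_a^2$ be the sum of $k$ independent copies of $\|Y\|^2I_{A_a}I\{\|Y\|\le t\}$, formed from the same sample as $V_1,\ldots,V_k$. Then $\sum_{i\le k}g_iV_i$ has the law of $\sum_ag_a\xi_au_a$. Put $\mu_a^2=\E\xi_a^2$. We have ${\rm Var}(\xi_a^2)\le t^2\mu_a^2$, and so $\E|\xi_a-\mu_a|\le t$. The family $y=(\mu_au_a)_{a\le N}$ has $s(y)\le\sqrt k$ and $w(y)\le\sqrt k\,\sigma$. By (\ref{P}),
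\[
M_k(V)\le C\big(\Gamma(y)+Nt\big)\le C\sqrt k\,\big(1+\sqrt{LLN}\,\sigma\big).
\]

For $Z$ we have $\PP\{Z\ne0\}\le N^2/k$. Let $b=\lfloor k/N^2\rfloor$ and $k'=\lceil k/b\rceil$, so that $k'\le3N^2$ and $k\le bk'\le2k$. The block sum $\tilde Z=\sum_{i\le b}\ve_iZ_i$ satisfies $\sigma(\tilde Z)\le\sqrt b\,\sigma$ and
\[
\|\tilde Z\|_2^2\le b\,\E\|Z\|^2+b^2(\E\|Z\|)^2\le b\big(1+b\,\PP\{Z\ne0\}\big)\le2b.
\]
Applying (\ref{HW}) to $\tilde Z$, we get
\[
M_k(Z)\le M_{k'}(\tilde Z)\le C\sqrt k\,\big(1+\sqrt{LL(3N^2)}\,\sigma\big).
\]
Adding the three estimates finishes the proof. $\Box$

\begin{prop}\label{P2}
Let $B$ have {\rm(U)} and put $k_j=\exp\exp(4^j)$, $j\ge1$. Suppose that $x$ is the union of families $x^{(1)},\ldots,x^{(J)}$, where $x^{(j)}$ has at most $k_j^2$ members. Then
\[
R(x)\le C\Big(s(x)+\sum_{j=1}^J\sqrt j\;w(x^{(j)})\Big).
\]
\end{prop}
{\bf Proof.} Split $x^{(j)}$ into $y^{(j)}$ and $z^{(j)}$ as in (\ref{split}), with $\delta=2^{-j}$. Let $y$ and $z$ be the concatenations of these families in the order of increasing $j$. Then $s(y)\le s(x)$, $s(z)\le2s(x)$ and $\Gamma(x)\le\Gamma(y)+\Gamma(z)$.

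If the $k$-th member of $z$ belongs to $z^{(j)}$, then $k\le jk_j^2$, so $LLk\le C4^j$. Also
\[
w(z_k,z_{k+1},\ldots)\le\sum_{i\ge j}w(z^{(i)})\le2^{1-j}s(x).
\]
Hence $W(z)\le Cs(x)$. If the $k$-th member of $y$ belongs to $y^{(j)}$, then $k\le j\exp(2^{j\kappa})$, so $LLk\le Cj$. Hence
\[
W(y)\le C\max_j\sqrt j\sum_{i\ge j}w(x^{(i)})\le C\sum_i\sqrt i\;w(x^{(i)}).
\]
Now apply (\ref{U}) to $y$ and to $z$. $\Box$

\begin{prop}\label{P3}
Inequality (\ref{P}) implies $T_k\le C\sqrt{\log^*k}$.
\end{prop}
{\bf Proof.} Let $\varphi(t)=\exp((4LLt)^{\kappa/2})$. This function is non-decreasing, and there is $k^*>1$ such that for $t\ge k^*$,
\[
\varphi(\varphi(t))\le\exp\big(C(L_3t)^{\kappa/2}\big)\le Lt.
\]
Let $x$ have $k$ members and $s(x)\le1$. As long as the current family has $n\ge k^*$ members, split it as in (\ref{split}) with $\delta=(4LLn)^{-1/2}$, put $z$ aside and continue with $y$. By (\ref{P}), each family put aside has $\Gamma(z)\le C$. Two consecutive steps reduce $n$ to at most $Ln$. So we stop after at most $2\log^*k$ steps, and the family that remains also has $\Gamma\le C$.

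Thus $\sum_ig_ix_i$ has the law of $G_1+\cdots+G_m$, where $m\le2\log^*k+1$ and the $G_j$ are independent centered Gaussian vectors with $\E\|G_j\|^3\le C$. Moreover $\sum_j\E f^2(G_j)\le1$ for $f\in B_1^*$. Apply (\ref{P}) to the random family $G=(G_1,\ldots,G_m)$. By symmetry and Lemma \ref{Lw},
\[
\Gamma(x)=\E R(G)\le C\big(\sqrt m+\sqrt{LLm}\;m^{1/3}\big)\le C\sqrt m.\qquad\Box
\]

\section{Proofs of the characterizations}

Let $\{c_n\}$ be a normalizing sequence and let $X$ satisfy (\ref{MOM}). Put $X^{(n)}=XI\{\|X\|\le c_n\}$. We shall use that
\begin{equation}\label{trunc}
v_n:=n\E\|X^{(n)}\|^2/c_n^2\to0,\qquad n\E\|X-X^{(n)}\|=o(c_n).
\end{equation}
To see this, let $c_0=0$ and $p_j=\PP\{c_{j-1}<\|X\|\le c_j\}$, so that $\sum_jjp_j<\infty$. For $j\le n$ the ratio $nc_j^2/c_n^2$ is at most $j$, and it tends to $0$ for fixed $j$. For $j>n$ and $n$ large we have $nc_j/c_n\le2j$. Both claims follow by dominated convergence. By symmetrization we conclude that
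\begin{equation}\label{sym}
\E\|S_n\|\le2M_n(X)\le2M_n(X^{(n)})+o(c_n).
\end{equation}

\subsection{The sufficiency parts}

If $\alpha_0=\infty$, the limsup is infinite by Theorem B. If $\alpha_0<\infty$, it is enough by the same theorem to prove $\beta_0=0$. So we assume $\alpha_0<\infty$ and fix $\alpha>\alpha_0$.\medskip

\nin{\bf Proof of Theorem \ref{T2}(i).} For large $n$, the terms of the series in (\ref{alpha}) with index $l\ge n$ add up to at most 1. By (\ref{reg}), $h(l)\le2h(n)$ for $n\le l\le n\exp((Ln)^\tau)$. Summing over these $l$ and using $H(a_l)\ge H(a_n)$, we get
\[
(Ln)^\tau\exp\big(-\alpha^2h(n)/H(a_n)\big)\le1.
\]
That is, $\sigma^2(X^{(n)})=H(a_n)\le\alpha^2h(n)/(\tau LLn)$. Proposition \ref{P1} yields
\[
M_n(X^{(n)})/a_n\le C\big(\sqrt{v_n}+\alpha\sqrt{L_3n/LLn}\,\big)\to0,
\]
and $\beta_0=0$ follows from (\ref{sym}). $\Box$\medskip

\nin{\bf Proof of Theorem \ref{T3}(i).} Let $k_j$ be as in Proposition \ref{P2} and put $k_0=1$. For given $n$, let $J$ be the least $j\ge1$ with $k_j^2\ge n$. We claim that for large $n$,
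\begin{equation}\label{Hj}
nH(c_n/k_{j-1})\le\alpha^24^{1-j}c_n^2,\qquad1\le j\le J.
\end{equation}
For $j=1$ this follows from $nH(c_n)\le v_nc_n^2$. For $j\ge2$ write $k=k_{j-1}$, so that $k<\sqrt n$, and consider the integers $m$ with $2n/k\le m\le n$. They exceed $\sqrt n$. Hence for large $n$ the corresponding terms in (\ref{alpha}) add up to at most 1, and $c_n/c_m\le2n/m\le k$. Also $c_m^2/m\le c_n^2/n$. The sum of $1/m$ over this range is at least $\log(k/3)\ge\frac12\log k$. Therefore
\[
\tfrac12(\log k)\exp\Big(-\frac{\alpha^2c_n^2}{2nH(c_n/k)}\Big)\le1.
\]
Since $\log\log k=4^{j-1}\ge2\log2$, this gives (\ref{Hj}).

Let $Y_i=X_iI\{\|X_i\|\le c_n\}$ for $i\le n$. For $j<J$, let $x^{(j)}$ consist of the $Y_i$ with $c_n/k_j<\|Y_i\|\le c_n/k_{j-1}$. Let $x^{(J)}$ consist of those with $\|Y_i\|\le c_n/k_{J-1}$. The event $\Omega_n=\{\sum_i\|Y_i\|^2\le c_n^2\}$ has probability at least $1-v_n$, and on it each $x^{(j)}$ has at most $k_j^2$ members. Applying Lemma \ref{Lw} to the variables $Y_iI\{\|Y_i\|\le c_n/k_{j-1}\}$ and using (\ref{Hj}), we obtain
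\[
\E w^2(x^{(j)})/c_n^2\le\min(v_n,\alpha^24^{1-j})+C(v_n/k_{j-1})^{2/3}.
\]
By Proposition \ref{P2}, $c_n^{-1}\E\big[\|\sum_{i\le n}\ve_iY_i\|I_{\Omega_n}\big]$ is at most
\[
C\sqrt{v_n}+C\sum_{j\ge1}\sqrt j\,\Big(\min(\sqrt{v_n},\alpha2^{1-j})+(v_n/k_{j-1})^{1/3}\Big),
\]
which tends to $0$ by dominated convergence. Together with (\ref{trunc}) this shows that $\sum_{i\le n}\ve_iX_i/c_n\to0$ in probability. The last statement of Theorem B, applied to $\ve_1X$, gives $M_n(X)=o(c_n)$. Hence $\beta_0=0$. $\Box$

\subsection{The necessity part for regular normalizations}

We prove Theorem \ref{T2}(ii). Assume that (HW) fails. We write $H_Z$ for the function $H$ of a variable $Z$.

\begin{lem}\label{Lblock}
For all $K,\eta>0$ there is a symmetric variable $Z$ with finitely many values such that
\begin{gather}
\PP\{Z\ne0\}+\E\|Z\|+\E\Psi^{-1}(\|Z\|)\le\eta,\label{b1}\\
H_Z(a_l)\le\eta\,h(l)/LLl,\qquad l\ge1,\label{b2}\\
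\sup_{l\ge1}M_l(Z)/a_l=K.\label{b3}
\end{gather}
\end{lem}
{\bf Proof.} Let $\gamma>0$ be small. As (\ref{HW0}) fails, there are $k$ and a symmetric $Y$ with finitely many values such that
\[
M_k(Y)\ge(2K+1)\sqrt k,\qquad\|Y\|_2\le\gamma,\qquad\sigma^2(Y)\le\gamma^2/LLk.
\]
From $M_k(Y)\le k\gamma$ we get $k\ge\gamma^{-2}$, so $k$ is large. Replace by $0$ all values of $Y$ of norm less than $k^{-1/2}$. We then still have $M_k(Y)\ge2K\sqrt k$. Put
\[
m=\big\lceil\exp\big((L(k^2))^{1/\tau}\big)\big\rceil,\qquad n=k^2m.
\]
Then $LLm\le CLLk$, and $h(n)\le2h(m)$ by (\ref{reg}).

Let $Z=\zeta a_nY/\sqrt k$, with $\zeta$ as in (\ref{samp2}). Then $M_n(Z)\ge Ka_n$. The nonzero values of $Z$ have norm at least $a_n/k\ge a_m$, and
\[
\E\|Z\|^2\le2\gamma^2h(m),\qquad\sigma^2(Z)\le C\gamma^2h(m)/LLm.
\]
For $t\ge a_m$ we have $1\le t\le\Psi^{-1}(t)\le t^2/h(m)$, since $m$ is large. So the left side of (\ref{b1}) is at most $6\gamma^2$. Next, $H_Z(a_l)=0$ for $l<m$. For $l\ge m$ we have $H_Z(a_l)\le C\gamma^2h(l)/LLl$, because $h(t)/LLt$ is non-decreasing on $[m,\infty)$. Thus (\ref{b1}) and (\ref{b2}) hold if $\gamma$ is small enough.

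Finally, multiply $Z$ by an independent Bernoulli variable $\zeta'$ with mean $\rho$. This preserves (\ref{b1}) and (\ref{b2}). Each $M_l(\zeta'Z)$ is continuous in $\rho$ and is at most $M_l(Z)=O(\sqrt l)=o(a_l)$. Hence $\sup_lM_l(\zeta'Z)/a_l$ is continuous in $\rho$. It vanishes at $\rho=0$ and is at least $K$ at $\rho=1$, so (\ref{b3}) holds for some $\rho$. $\Box$\medskip

Fix $0<\eta\le1$ with $2\eta\le\epsilon^2$. Let $K_j=\beta$ if $\beta<\infty$, and $K_j=j$ otherwise. We choose variables $Z_j$ and integers $0=l_0<l_1<\cdots$ by induction. Given $l_{j-1}$, take $Z_j$ from Lemma \ref{Lblock} with parameters $K_j$ and $\eta_j\le2^{-j}\eta$. Since $M_l(Z_j)\le l\eta_j$, we can choose $\eta_j$, and then $l_j$, in such a way that
\begin{equation}\label{hump}
M_l(Z_j)\le2^{-j}\min(1,K_j)\,a_l\qquad\mbox{for }l\notin(l_{j-1},l_j].
\end{equation}
By (\ref{b1}), the $Z_j$ can be defined on one probability space so that the events $\{Z_j\ne0\}$ are disjoint. Then $X=\sum_jZ_j$ is symmetric and satisfies (\ref{MOM}). By (\ref{b2}) we have $H(a_l)\le\eta h(l)/LLl$, whence $\alpha_0\le\sqrt{2\eta}\le\epsilon$.

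For $l_{j-1}<l\le l_j$,
\[
\big|\E\|S_l\|-M_l(Z_j)\big|\le\sum_{i\ne j}M_l(Z_i).
\]
The right side is $o(a_l)$ as $l\to\infty$, by (\ref{hump}), dominated convergence and the fact that $M_l(Z_i)=o(a_l)$ for fixed $i$. By (\ref{b3}) and (\ref{hump}), the maximum of $M_l(Z_j)/a_l$ over $(l_{j-1},l_j]$ is $K_j$. Hence $\beta_0=\beta$. If $\beta=\infty$, Theorem B shows that $\{S_n/a_n\}$ is almost surely unbounded. This completes the proof of Theorem \ref{T2}. $\Box$

\subsection{The necessity part for general normalizations}

We prove Theorem \ref{T3}(ii). If (U) fails, there are families $x_j=(x_{j,1},\ldots,x_{j,N_j})$, $j\ge1$, with $N_j\ge2$ and
\[
s(x_j)\le1/j,\qquad W(x_j)\le1/j,\qquad R(x_j)\ge j+2.
\]
Replace $x_{j,i}$ by $0$ whenever $\|x_{j,i}\|<i^{-2}$. The first two bounds are preserved, and now $R(x_j)\ge j$.

We construct $h$ together with integers $m_1<n_1<m_2<n_2<\cdots$, where $m_1=2$ and $n_j=N_j^4m_j$. Let $h=h_1=1$ on $[0,n_1]$. Suppose that $h$ has been defined up to $n_j$ and is equal to $h_j$ on $[m_j,n_j]$. Put
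\[
h(t)=h_j\,(t/n_j)^{1/j},\qquad n_j\le t\le m_{j+1},
\]
where $m_{j+1}>n_j$ is so large that $h_{j+1}:=h(m_{j+1})$ satisfies
\begin{equation}\label{grow}
\frac{h_{j+1}}{(j+1)^2LLN_{j+1}}\ge\frac{2h_j}{j^2}.
\end{equation}
Then let $h=h_{j+1}$ on $[m_{j+1},n_{j+1}]$. As a function of $\log t$, $\log h(t)$ is $(1/j)$-Lipschitz for $t\ge m_j$. So $h$ is an unbounded member of $\mathcal H$.

For each pair $(j,i)$, let $X$ take each of the values $\pm a_{n_j}x_{j,i}$ with probability $1/(2n_j)$, and let $X=0$ otherwise. This is possible because $\sum_jN_j/n_j\le\sum_j1/m_j\le1$. If $x_{j,i}\ne0$, then $n_j\|x_{j,i}\|^2$ lies in $[m_j,n_j]$, where $h$ is constant. Therefore
\begin{equation}\label{level}
\Psi^{-1}\big(a_{n_j}\|x_{j,i}\|\big)=n_j\|x_{j,i}\|^2\ge n_j/i^4\ge m_j.
\end{equation}
Hence $\E\Psi^{-1}(\|X\|)=\sum_js^2(x_j)<\infty$, and (\ref{MOM}) holds. Discarding the terms that come from the other families and using (\ref{samp1}), we get $\E\|S_{n_j}\|\ge ja_{n_j}/2$. So $\beta_0=\infty$, and by Theorem B it remains to show that $\alpha_0=0$.

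Let $m_j\le l<m_{j+1}$. By (\ref{level}), the families with index greater than $j$ do not contribute to $H(a_l)$. By (\ref{grow}), those with smaller index contribute at most $\sum_{j'<j}h_{j'}/j'^2\le h_j/(j^2LLN_j)$. In the $j$-th family only the members with $i\ge(n_j/l)^{1/4}$ contribute. As $W(x_j)\le1/j$ and $(n_j/l)^{1/4}\le N_j$, we conclude that
\[
H(a_l)\le\frac{2h_j}{j^2\,LL\big((n_j/l)^{1/4}\big)}.
\]
Fix $\alpha>0$ and put $A_j=\alpha^2j^2/4$. Group the indices $l$ according to the integer part $u$ of $|\log(l/n_j)|$, treating $l\le n_j$ and $l>n_j$ separately. In each group the sum of $1/l$ is at most 2. Thus, once $A_j\ge2$,
\begin{align*}
\sum_{m_j\le l<m_{j+1}}\frac1l\exp\Big(-\frac{\alpha^2h(l)}{2H(a_l)}\Big)
&\le2\sum_{u\ge0}\Big(\exp\big(-A_jL(u/4)\big)+\exp\big(-A_je^{u/j}\big)\Big)\\
&\le2e^{-A_j}\sum_{u\ge0}\Big(e^{2-2L(u/4)}+e^{-u/j}\Big)\le Cje^{-A_j}.
\end{align*}
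This is summable in $j$ for every $\alpha>0$, so $\alpha_0=0$. $\Box$

\subsection{Proofs of Theorem \ref{T4} and the corollaries}

{\bf Proof of Corollary \ref{C1}.} Take $h(t)=2LLt$, so that $\alpha_0=\sigma(X)$. By Theorems \ref{T2}(i) and A, (a) implies (b), (c) and (d).

Suppose that (a) fails. The variable $X$ of Sect.\ 4.2 satisfies (\ref{LT1}), and (\ref{b2}) gives $\sigma^2(Z_j)\le2\eta_j$. Since each $Z_j$ is bounded and $\sum_j\eta_j<\infty$, the family $\{f^2(X):f\in B_1^*\}$ is uniformly integrable. The choice $\beta=\infty$ contradicts (b) and (c). For $\beta=1$ and $\epsilon=1/2$, Theorem B gives a limsup in $[1,3/2]$ while $\sigma(X)\le1/2$. This contradicts (d). $\Box$\medskip

\nin{\bf Proof of Theorem \ref{T4}.} By Corollary \ref{C1} the space has (HW), and hence satisfies (\ref{P}). Apply Proposition \ref{P3}. $\Box$\medskip

\nin{\bf Proof of Corollary \ref{C2}.} If $B$ has type 2, so does $\ell_p(B)$. Conversely, suppose that $\ell_p(B)$ has (HW), and let $x$ be a family in $B$ with $s(x)=1$. Let $Y$ take each of the values $\pm x_i/\|x_i\|$ with probability $\|x_i\|^2/2$, and set
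\[
Z=D^{-1/p}(Y_1,\ldots,Y_D,0,0,\ldots)\in\ell_p(B).
\]
Then $\|Z\|=1$, and $M_k(Z)\ge M_k(Y)$ by Jensen's inequality. The coordinates are independent and centered, and the exponent conjugate to $p$ is at most 2, so $\sigma(Z)\le D^{-1/p}$. Letting $D\to\infty$ in (\ref{HW}) gives $M_k(Y)\le C\sqrt k$. Letting $k\to\infty$, we obtain $\Gamma(x)\le C$ from the finite-dimensional central limit theorem. $\Box$

\section{Proof of Theorem \ref{T1} and a second example}

Define $r\in(2,\infty)$ by $1/2-1/r=\theta$. Put $b_1=16$ and, for $j\ge1$,
\[
\frac1{p_j}=\frac12+\frac1{\log_2b_j},\qquad d_j=b_j^{\,j},\qquad b_{j+1}=\big\lceil\exp\exp(2^jd_j)\big\rceil.
\]
Then $4/3\le p_j<2$ and
\begin{equation}\label{par}
b_j^{1/p_j-1/2}=2,\qquad d_j^{1/p_j-1/2}=2^j,\qquad LLb_{j+1}\ge2^jd_j.
\end{equation}
On $\mathbb R^d$ we use the normalized norms $|u|_p=(d^{-1}\sum_{a\le d}|u(a)|^p)^{1/p}$, which increase with $p$. Let $B$ be the space of sequences $z=(z_j)_{j\ge1}$ with $z_j\in\mathbb R^{d_j}$ for which
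\begin{equation}\label{norm}
\|z\|^2=\Big(\sum_j|z_j|_2^r\Big)^{2/r}+\sum_j|z_j|_{p_j}^2<\infty.
\end{equation}
The coordinate vectors form a 1-unconditional basis of $B$. The space embeds isometrically into an $\ell_2$-sum of uniformly convex spaces with a common modulus of convexity, so it is uniformly convex (Day (1941)).

The second term in (\ref{norm}) will destroy type 2, and the first will make up for this in any single block. By Theorem \ref{T3} it is enough to verify (U) and the lower bound on $T_k$.

\subsection{Property (U)}

Let $x=(x_1,\ldots,x_N)$ be a family in $B$, and let $x_{i,j}\in\mathbb R^{d_j}$ be the $j$-th component of $x_i$. An $\ell_r$-sum of Hilbert spaces has type 2. So the first term in (\ref{norm}) contributes at most $Cs^2(x)$ to $\E\|\sum_i\ve_ix_i\|^2$. To estimate $\sum_j\E|\sum_i\ve_ix_{i,j}|_{p_j}^2$, we divide the indices $i$ into three ranges for each $j$.

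For $i\le b_j$ we use that $L_p$ has type $p$ with constant 1 when $1\le p\le2$. With H\"older's inequality and (\ref{par}) this gives
\[
\E\Big|\sum_{i\le b_j}\ve_ix_{i,j}\Big|_{p_j}^2\le C\Big(\sum_{i\le b_j}|x_{i,j}|_{p_j}^{p_j}\Big)^{2/p_j}\le4C\sum_i|x_{i,j}|_{p_j}^2.
\]
The sum of these bounds over $j$ is at most $4Cs^2(x)$.

For $b_j<i\le b_{j+1}$ we pass to the Euclidean norm:
\[
\E\Big|\sum_{b_j<i\le b_{j+1}}\ve_ix_{i,j}\Big|_{p_j}^2\le\sum_{b_j<i\le b_{j+1}}|x_{i,j}|_2^2\le\sum_{b_j<i\le b_{j+1}}\|x_i\|^2.
\]
These ranges are disjoint for different $j$, so the sum over $j$ is at most $s^2(x)$.

For $i>b_{j+1}$, note that the $d_j$ functionals $z\mapsto z_j(a)/\sqrt{d_j}$ belong to $B_1^*$ and that their squares add up to $|z_j|_2^2$. Hence
\[
\E\Big|\sum_{i>b_{j+1}}\ve_ix_{i,j}\Big|_{p_j}^2\le\sum_{i>b_{j+1}}|x_{i,j}|_2^2\le\frac{d_jW^2(x)}{LLb_{j+1}}\le2^{-j}W^2(x).
\]
Altogether $R^2(x)\le C(s^2(x)+W^2(x))$, which is (U).

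\subsection{The lower bound for $T_k$}

Fix $m\ge1$ and put $D=d_1\cdots d_m$. Let $e_a$ denote the standard unit vectors. For ${\bf a}=(a_1,\ldots,a_m)$ with $1\le a_j\le d_j$, define
\[
x_{\bf a}=D^{-1/2}\big(\sqrt{d_1}\,e_{a_1},\ldots,\sqrt{d_m}\,e_{a_m},0,0,\ldots\big).
\]
By (\ref{par}), $|\sqrt{d_j}\,e_a|_2=1$ and $|\sqrt{d_j}\,e_a|_{p_j}=2^{-j}$. So this family of $D$ vectors has $s^2(x)\le m^{2/r}+1$.

Let $S=\sum_{\bf a}\ve_{\bf a}x_{\bf a}$, with components $S^{(j)}$. For $j\le m$, each coordinate of $S^{(j)}$ is a sum of $D/d_j$ independent signs, divided by $\sqrt{D/d_j}$. Such a variable has second moment 1 and fourth moment at most 3, hence absolute mean at least $1/\sqrt3$. Thus $\E|S^{(j)}|_{p_j}\ge\E|S^{(j)}|_1\ge1/\sqrt3$, and by Jensen's inequality
\[
R(x)\ge\Big(\sum_{j\le m}\big(\E|S^{(j)}|_{p_j}\big)^2\Big)^{1/2}\ge\sqrt{m/3}.
\]
Since $D\le b_{m+1}$, it follows that $T_k\ge m^\theta/\sqrt6$ for $k\ge b_{m+1}$. Finally, $2^jd_j\le\exp(b_j^2)$ gives $\log^*b_{j+1}\le\log^*b_j+C$. Hence $\log^*k\le Cm$ for $b_{m+1}\le k<b_{m+2}$. As $T_k\ge1$ for all $k$, this completes the proof of Theorem \ref{T1}. $\Box$

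\subsection{A space with (HW) but without (U)}

Let $E$ be the 2-convexified Tsirelson space of Figiel and Johnson (1974). We need the following known properties; see Johnson (1980), Casazza and Shura (1989), or Section 2 of Casazza and Nielsen (2003), in particular Proposition 2.6.\medskip

\nin{\bf Fact B} {\it The space $E$ is reflexive, has type 2 and is not isomorphic to a Hilbert space. It has a normalized 1-unconditional basis $\{t_j\}$ with $\|\sum_j\lambda_jt_j\|^2\le\sum_j\lambda_j^2$. There is a constant $D$ such that, for all $n$, every subspace of dimension at most $2^n$ of $E_n=\overline{\rm span}\{t_j:j\ge n\}$ is $D$-isomorphic to a Hilbert space.}

\begin{prop}
The space $B=E^*$ has {\rm(HW)} but not {\rm(U)}.
\end{prop}
{\bf Proof.} Let $\{e_j\}$ be the dual basis, so that $B_n=\overline{\rm span}\{e_j:j\ge n\}$ is the dual of $E_n$. By Fact B, any $2^n$ vectors in $E_n$ satisfy the cotype 2 inequality with a constant independent of $n$. Since $E$ has type 2, the Rademacher projection is bounded on $L_2(E)$ (Pisier (1982)). By duality, any $2^n$ vectors in $B_n$ satisfy $R(x)\le Cs(x)$. Also, the span of at most $2^n$ of the vectors $e_j$, $j\ge n$, is $D$-isomorphic to a Hilbert space.

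Given $k$, put $n_0=k$ and $n_i=\max(1,\lceil\log_2n_{i-1}\rceil)$ for $i=1,2,3$. Decompose a square integrable $Y$ according to the coordinate ranges $[n_1,\infty)$, $[n_2,n_1)$, $[n_3,n_2)$ and $[1,n_3)$. By the preceding remarks, each of the first three parts has $M_k\le C\sqrt k\,\|Y\|_2$. Estimating the last part coordinate by coordinate gives $M_k\le n_3\sqrt k\,\sigma(Y)$. As $n_3\le C\sqrt{LLk}$, we have proved (\ref{HW}). In particular $B$ has type $3/2$.

Suppose that $B$ had (U). Given finitely many $\lambda_j$ with $\sum_j\lambda_j^2=1$, list the vectors $\lambda_je_j$ in order of non-increasing norm as $x_1,\ldots,x_N$. Then $\|x_i\|\le i^{-1/2}$. Unconditionality, type $3/2$ and H\"older's inequality give
\[
w(x_k,\ldots,x_N)=\sup_{\sum\mu_i^2\le1}\Big\|\sum_{i\ge k}\mu_ix_i\Big\|\le C\Big(\sum_{i\ge k}\|x_i\|^6\Big)^{1/6}\le Ck^{-1/3}.
\]
So $W(x)\le C$, and (U) yields $\|\sum_j\lambda_je_j\|=R(x)\le C$. On the other hand $\|\sum_j\lambda_je_j\|\ge1$, by Fact B and duality. Thus $B$ would be isomorphic to $\ell_2$, a contradiction. $\Box$

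\begin{center}
{\bf REFERENCES}
\end{center}
\begin{description}
\item {\sc Acosta, A. de} (1981) Inequalities for $B$-valued random vectors with applications to the strong law of large numbers. {\em Ann. Probab.} {\bf 9}, 157--161.
\item {\sc Casazza, P. G. and Nielsen, N. J.} (2003) A Banach space with a symmetric basis which is of weak cotype 2 but not of cotype 2. {\em Studia Math.} {\bf 157}, 1--16. Numbering as in arXiv:math/0102212.
\item {\sc Casazza, P. G. and Shura, T. J.} (1989) {\em Tsirelson's Space.} Lecture Notes in Mathematics {\bf 1363}, Springer, Berlin.
\item {\sc Cuny, C.} (2015) A compact LIL for martingales in 2-smooth Banach spaces with applications. {\em Bernoulli} {\bf 21}, 374--400.
\item {\sc Day, M. M.} (1941) Some more uniformly convex spaces. {\em Bull. Amer. Math. Soc.} {\bf 47}, 504--507.
\item {\sc Einmahl, U. and Li, D.} (2005) Some results on two-sided LIL behavior. {\em Ann. Probab.} {\bf 33}, 1601--1624.
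\item {\sc Einmahl, U. and Li, D.} (2008) Characterization of LIL behavior in Banach space. {\em Trans. Amer. Math. Soc.} {\bf 360}, 6677--6693. Numbering as in arXiv:math/0608687.
\item {\sc Figiel, T. and Johnson, W. B.} (1974) A uniformly convex Banach space which contains no $\ell_p$. {\em Compositio Math.} {\bf 29}, 179--190.
\item {\sc Frieze, A. and Kannan, R.} (1999) Quick approximation to matrices and applications. {\em Combinatorica} {\bf 19}, 175--220.
\item {\sc Goodman, V., Kuelbs, J. and Zinn, J.} (1981) Some results on the LIL in Banach space with applications to weighted empirical processes. {\em Ann. Probab.} {\bf 9}, 713--752.
\item {\sc Hoffmann-J{\o}rgensen, J. and Pisier, G.} (1976) The law of large numbers and the central limit theorem in Banach spaces. {\em Ann. Probab.} {\bf 4}, 587--599.
\item {\sc Johnson, W. B.} (1980) Banach spaces all of whose subspaces have the approximation property. In: {\em Special Topics of Applied Mathematics}, North-Holland, Amsterdam, 15--26.
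\item {\sc Johnson, W. B. and Naor, A.} (2010) The Johnson--Lindenstrauss lemma almost characterizes Hilbert space, but not quite. {\em Discrete Comput. Geom.} {\bf 43}, 542--553.
\item {\sc Ledoux, M.} (1981) Loi du logarithme it\'er\'e et types $\Phi$ d'espaces de Banach. {\em Ann. Sci. Univ. Clermont-Ferrand 2, Math.} {\bf 69}, no. 19, 207--220.
\item {\sc Ledoux, M. and Talagrand, M.} (1988) Characterization of the law of the iterated logarithm in Banach spaces. {\em Ann. Probab.} {\bf 16}, 1242--1264.
\item {\sc Ledoux, M. and Talagrand, M.} (1991) {\em Probability in Banach Spaces.} Springer, Berlin.
\item {\sc Maurey, B. and Pisier, G.} (1976) S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach. {\em Studia Math.} {\bf 58}, 45--90.
\item {\sc Pisier, G.} (1976) Le th\'eor\`eme de la limite centrale et la loi du logarithme it\'er\'e dans les espaces de Banach. {\em S\'eminaire Maurey--Schwartz 1975--76}, expos\'es 3 et 4.
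\item {\sc Pisier, G.} (1982) Holomorphic semi-groups and the geometry of Banach spaces. {\em Ann. of Math.} {\bf 115}, 375--392.
\end{description}

\end{document}
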